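\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Ind}{\operatorname{Index}}
\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\Re}{\operatorname{Re}}
\title{Minimal Two Spheres of Every Large Morse Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Suppose that a closed manifold of dimension at least three, with a bumpy metric, contains one unstable immersed minimal two sphere. We prove that every large integer is the Morse index of an immersed minimal two sphere, and that the number of such spheres grows faster than any power of the index. This applies to every bumpy metric on $S^3$ and to generic metrics of positive isotropic curvature on $S^n$. In dimension three we also prove that the number of minimal two spheres grows at least exponentially with the area.
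\end{abstract}
\maketitle

\section{Introduction}

A \emph{minimal sphere} in a closed Riemannian manifold $(M^n,g)$ is a nonconstant harmonic map $S^2\to M$. Sacks and Uhlenbeck \cite{SU} showed that one exists whenever the universal cover of $M$ is not contractible. Colding and Minicozzi \cite{CM} realized the width of a class in $\pi_3(M)$ by finitely many minimal spheres, and Sun \cite{Sun} bounded the sum of their Morse indices by one for generic metrics. Pigati and Rivi\`ere \cite{PR} obtained index bounds for families with more parameters. These are upper bounds. They do not say which indices occur, or how often, because a min-max construction with many parameters may return branched covers of spheres that are already known.

For hypersurfaces that question is the following conjecture of Marques and Neves, whose analogue for spheres is raised in the introduction of \cite{Sun}.

\smallskip
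\noindent\textbf{Morse Index Conjecture.} \emph{A generic metric has a closed minimal hypersurface of each positive Morse index.}
\smallskip

\noindent It was settled in ambient dimensions three to seven in \cite{ChM,MN,Z}. Those proofs need codimension one and do not prescribe the topology. We prove the analogue for two spheres and all large indices, in any codimension, provided that one unstable sphere is present.

\begin{theorem}[Main Theorem]\label{main}
Let $(M^n,g)$ be a closed manifold with $n\ge3$ and $g$ bumpy. Suppose that $M$ contains an unstable immersed minimal sphere. Then there is $c>0$ such that, for every sufficiently large integer $I$, there are at least
\[\exp\big(c(\log I)^2\big)\]
immersed minimal spheres in $M$ with pairwise distinct images and Morse index exactly $I$.
\end{theorem}

These spheres have no branch points, so none of them is a multiple cover of another sphere.

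\begin{corollary}\label{cor}
The conclusion of Theorem \ref{main} holds
\begin{enumerate}
\item for every bumpy metric on a closed three manifold with finite fundamental group;
\item for a generic metric of positive isotropic curvature on a closed manifold of dimension $n\geq4$ with $\pi_j(M)\ne0$ for some $j\ge2$.
\end{enumerate}
\end{corollary}

In codimension one there is more room, and we obtain exponential growth.

\begin{theorem}\label{exp}
Let $(M^3,g)$ be closed and contain a nondegenerate unstable immersed minimal sphere. Then there is $c>0$ such that, for all large $a$, there are at least $e^{ca}$ immersed minimal spheres with pairwise distinct images and area at most $a$. In particular this holds for every bumpy metric on $S^3$.
\end{theorem}

We compare these statements with earlier counts. Micallef and Moore \cite{MM} and Moore \cite{Mo1} counted minimal spheres of low index under curvature assumptions, in a range where covers and bubbles cannot interfere. In $S^3$, Haslhofer and Ketover \cite{HK} found two embedded minimal spheres for bumpy metrics. Wang and Zhou found four \cite{WZ1}, and two for arbitrary metrics \cite{WZ2}. When $n=3$ our spheres cannot in general be embedded, by the compactness theorem of Choi and Schoen \cite{CS}. When $n\ge5$ their images are embedded for generic metrics \cite{W2}. Small indices can be missing: under positive isotropic curvature every minimal sphere has index at least $(n-3)/2$ \cite{MM}.

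One limitation should be stated. For a general generic metric in dimension $n\ge4$ we have not removed the hypothesis that an unstable \emph{immersed} sphere exists. The case in which every unstable minimal sphere is a branched cover of a stable one is not treated here.

\subsection{Idea of the Proof for Theorem \ref{main}}
Let $v$ be the unstable sphere and $\iota$ its index. We attach $k$ copies of $v$, with reversed orientation, to one central copy by small catenoidal necks. The result is again a sphere. A neck of size $\varepsilon$ acts on the central copy like a spring of stiffness $1/|\log\varepsilon|$. When $|\log\varepsilon|$ is comparable to $k$, the springs together can balance an unstable direction of $v$. We reduce the harmonic map equation to a function $H$ of the positions, sizes and fluxes of the necks. A critical point of $H$ of index $j$ gives a minimal sphere of index $(k+1)\iota+3k-1-j$.

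The necks repel each other. We show that a collision raises $H$ by more than it costs to gather $k^{1/10}$ necks into a cluster and braid them. So a compact sublevel set of $H$ carries the mod $2$ homology of a braid group. The Morse inequalities then give many critical points of each index $j$ in a long range, and the ranges for successive $k$ overlap. For Theorem \ref{exp} we hang trees of further copies of $v$ on the attached ones, and get a different sphere for each tree.

The description of catenoidal necks as charges interacting through the Green's function of the Jacobi operator comes from doubling constructions, in particular those of Kapouleas and McGrath \cite{KM} and of Chu and Stern \cite{ChS}. The latter is the closest earlier work: it places the necks by a variational problem, without symmetry. Doublings have two sheets and high genus. Exponentially small area deficits also occur in \cite{KKMS}. Our gluing parameters are those of opening nodes, as in \cite{T}. The use of subharmonicity to separate charges goes back to Lieb; see \cite{RS}.

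Section 2 collects background material. Section 3 proves the finite dimensional Lemma \ref{repulsion}. Section 4 contains the gluing theorem and the proofs of the results above. The appendix shows that the spheres are distinct.

\section{Background Material}

\subsection{Minimal spheres}
Embed $M$ isometrically in $\mathbb R^N$ and let $\Pi$ be the nearest point projection. The energy is $E(u)=\frac12\int|\nabla u|^2$, which equals the area for a minimal sphere. We vary $u$ by $\Pi(u+X)$, with $X$ tangent to $M$ along $u$. The index of a minimal sphere is that of $\delta^2E$. A \emph{M\"obius field} along $u$ is $du(Z)$, with $Z$ a conformal vector field of $S^2$. A minimal sphere is \emph{nondegenerate} if the kernel of $\delta^2E$ consists of M\"obius fields. A metric is \emph{bumpy} if no closed immersed minimal submanifold has a nonzero normal Jacobi field. Bumpy metrics are generic \cite{W1}.

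Let $v$ be an immersed minimal sphere. We give $S^2$ the metric $v^*g$, with distance $d$ and area $A$. Let $\mathcal N$ be the normal bundle, let $\mathcal J=-\Delta^\perp-B$ be the Jacobi operator of area, and put $Q=\delta^2E(v)$.

\begin{proposition}[Ejiri--Micallef \cite{EM}]\label{em}
If $X$ has tangential part $X^\top$ and normal part $X^\perp$, then
\[Q(X,X)=\int\langle\mathcal JX^\perp,X^\perp\rangle+\|\bar\partial X^\top+\mathcal AX^\perp\|_{L^2}^2,\]
where $\mathcal A$ is a bundle map and the last norm is suitably normalized.
\end{proposition}

On $TS^2$ the operator $\bar\partial$ is onto, and its kernel consists of the conformal fields. Hence $Q$ and $\mathcal J$ have the same index, and $v$ is nondegenerate exactly when $\mathcal J$ is invertible. In that case, if a linear functional $f$ depends only on $X^\perp$, then
\begin{equation}\label{schur}
f(Q^{-1}f)=f(\mathcal J^{-1}f),
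\end{equation}
where $Q$ is inverted on any complement of its kernel.

From now on $v$ is a fixed nondegenerate immersed minimal sphere of index $\iota\ge1$. Positive constants $c,C$ depend only on $(M,g,v)$.

\subsection{The Green's function}
Let $G(x,y):\mathcal N_y\to\mathcal N_x$ be the kernel of $\mathcal J^{-1}$. We identify nearby fibers by parallel transport. Near the diagonal,
\[G(x,y)=\frac1{2\pi}\log\frac1{d(x,y)}+R(x,y),\]
where $R$ is Lipschitz and $R(x):=R(x,x)$ is smooth. The negative eigenspace of $\mathcal J$ is finite dimensional and consists of smooth sections. So every $\mathcal N$-valued measure $\nu$ of finite energy satisfies
\begin{equation}\label{pos}
\iint\langle G\,d\nu,d\nu\rangle\ge-C|\nu|(S^2)^2.
\end{equation}
If $n=3$, then $\mathcal N$ is a trivial line bundle and $G$ is a function which is bounded below. The first eigenfunction $\phi>0$ has eigenvalue $\lambda<0$, and $\int G(x,y)\phi(x)\,dx=\phi(y)/\lambda$. So there is $c_1>0$ with
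\begin{equation}\label{neg}
\min_xG(x,y)\le-2c_1\quad\text{for all }y\qquad(n=3).
\end{equation}

\subsection{Homology of configuration spaces}
Homology has $\mathbb F_2$ coefficients. Let $Z_0$ consist of the one point configuration $\{0\}$ in the unit disc. Let $Z_{a+1}$ consist of the configurations made by centering two members of $Z_a$, scaled by $1/4$, at a pair of opposite points of the circle of radius $1/2$. Then $Z_a$ is a closed manifold of dimension $2^a-1$, made of unordered configurations of $2^a$ points.

\begin{theorem}[Fuks \cite{F}, Cohen \cite{Co}, Nakaoka \cite{Na}]\label{braid}
Place the factors of each product $Z_{a_1}\times\dots\times Z_{a_r}$, with $a_1\le\dots\le a_r$ and $\sum2^{a_i}=\kappa$, in disjoint discs. These products represent a basis of the homology of the space of unordered configurations of $\kappa$ points in the disc. For $k\ge\kappa$, the map from this space to $BS_k$ given by the permutation monodromy is injective on homology.
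\end{theorem}

These cycles can be realized in the unit disc with mutual distances at least $c\kappa^{-3}$. For $j\le\kappa/2$, the number of them of dimension $j$ is the number $b(j)$ of partitions of $j$ into parts of the form $2^a-1$, $a\geq1$. We may use each part with $2\le a\le\frac13\log_2j$ any number of times up to $j^{1/3}$, and fill up with ones. Hence
\begin{equation}\label{bj}
b(j)\ge\exp\big(c(\log j)^2\big)\quad\text{for large }j.
\end{equation}

\section{Repulsion Lemma}

Throughout, $k$ is a large integer, and
\[L=k^{1/4},\qquad\delta=e^{-L},\qquad\kappa=\lfloor k^{1/10}\rfloor.\]

\begin{definition}
A \emph{$k$-tree} is a rooted tree with $m\le2k$ edges and depth at most $3\log_2k$, in which the root has $k$ children and every other vertex has at most two. The edges at the root are the \emph{spokes}. The \emph{star} has no other edges.
\end{definition}

Let $T$ be a $k$-tree. If $n\ge4$ we assume that $T$ is the star. Put $\eta=k^{-7/9}$ if $T$ is the star, and $\eta=\delta$ otherwise.

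Give each edge $e$ a position $p_e\in S^2$ and a weight $\theta_e$, with $\sum\theta_e=1$. Let $\mathcal D$ be the compact set of those $(p,\theta)$ for which
\begin{enumerate}
\item[(a)] $\theta_e\ge\delta$ for all $e$;
\item[(b)] $d(p_e,p_f)\ge\delta$ whenever $e\ne f$ share a vertex;
\item[(c)] $G(p_f,p_e)\le-c_1$ whenever $f$ is a child edge of $e$.
\end{enumerate}
Condition (c) is empty for the star. For $s=(s_e)\in\bigoplus\mathcal N_{p_e}$ define
\begin{equation}\label{GG}
\G(p,\theta)s\cdot s=\sum_e\Big(\frac{|s_e|^2}{2\pi}\log\frac1{\theta_e}+2\langle R(p_e)s_e,s_e\rangle\Big)+\sum_{(e,f)}\pm\langle G(p_e,p_f)s_f,s_e\rangle .
\end{equation}
The last sum runs over ordered pairs of distinct edges sharing a vertex. The sign is $+$ for siblings and $-$ for parent and child. Let $\mu(p,\theta)$ be the lowest eigenvalue of $\G(p,\theta)$, and let $\mu_0=\min_{\mathcal D}\mu$. For $|\sigma|=1$ put
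\[H(\sigma,p,\theta)=\G(p,\theta)\sigma\cdot\sigma .\]

\begin{lemma}[Repulsion lemma]\label{repulsion}
For large $k$ the following hold.
\begin{enumerate}
\item $-Ck\le\mu_0\le-ck$.
\item If $(p,\theta)\in\mathcal D$ and $\mu(p,\theta)\le\mu_0+\eta$, then all the inequalities (a), (b), (c) are strict.
\item If $T$ is the star and $j\le\kappa/2$, then the monodromy map $\{H\le\mu_0+\eta/2\}/S_k\to BS_k$ has rank at least $b(j)$ on $H_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: the size of $\mu_0$.} Let $\phi$ be an eigensection of $\mathcal J$ with negative eigenvalue. Choose the positions of the spokes independently and uniformly. Put $s_i=\phi(p_i)$ on the spokes, $s_e=0$ on the other edges, and $\theta_e=1/m$. The expected value of \eqref{GG} is
\[k(k-1)A^{-2}\langle\phi,\mathcal J^{-1}\phi\rangle+O(k\log k)\le-ck^2.\]
The event that (b) fails for the spokes has probability at most $Ck^2\delta^2$, so its contribution is negligible. The other edges can be placed according to (b) and (c), by \eqref{neg}. As $|s|^2\le Ck$, we get $\mu_0\le-ck$.

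For the lower bound, spread the vector $s_i$ of each spoke uniformly over the circle of radius $\delta^3$ about $p_i$, and apply \eqref{pos}. The self interactions, and the terms coming from other vertices, are $O(L|s|^2)$. So $\G s\cdot s\ge-C(\sum|s_i|)^2-CL|s|^2\geq -Ck|s|^2$.

\textbf{Step 2: elimination along the tree.} Fix $(p,\theta)$ as in (2) and write $\mu=\mu(p,\theta)=-k\Lambda$, so that $c\le\Lambda\le C$. Let $s$ be a lowest eigenvector, normalized so that the largest $|s_i|$ over the spokes is $1$.

In the form $\G-\mu$, keep the terms that involve only an edge $e$ and the edges below it, and minimize over the vectors on the edges below it. This leaves a form $\langle K_es_e,s_e\rangle$, where
\[K_e=k\Lambda+\frac1{2\pi}\log\frac1{\theta_e}+2R(p_e)-g_e,\qquad g_e=\mathbf b\cdot\mathbf A^{-1}\mathbf b .\]
Here $g_e=0$ if $e$ has no children. Otherwise $n=3$, the vector $\mathbf b$ has entries $b_f=G(p_f,p_e)\in[-C,-c_1]$ indexed by the child edges $f$, and the matrix $\mathbf A$ has diagonal entries $K_f$ and off-diagonal entry $G(p_f,p_{f'})=O(L)$. By induction from the leaves, $K_e=k\Lambda+O(L)$ and $g_e=O(1/k)$. Also $s_f=(\mathbf A^{-1}\mathbf b)_fs_e$, so
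\begin{equation}\label{decay}
c|s_e|/k\le|s_f|\le C|s_e|/k .
\end{equation}
In particular $|s|^2\le Ck$. We will repeatedly use the following consequence of the definition of $\mu_0$:
\begin{equation}\label{compare}
(p',\theta')\in\mathcal D,\quad|s'|^2\le Ck\quad\Longrightarrow\quad(\G(p',\theta')-\mu)s'\cdot s'\ge-Ck(\mu-\mu_0).
\end{equation}

\textbf{Step 3: moving one spoke.} Index the spokes by $i,j$ and put
\[W_i(x)=\frac1k\sum_{j\ne i}G(x,p_j)s_j,\qquad\text{so that}\quad|W_i|\le CL\]
at distance at least $\delta/2$ from the points $p_j$, $j\ne i$. The eigenvalue equation reads
\begin{equation}\label{eig}
W_i(p_i)=-k^{-1}K_is_i=-(\Lambda+O(k^{-3/4}))s_i .
\end{equation}
Call $x$ \emph{admissible} for $i$ if $d(x,p_j)\ge\delta$ for all $j\ne i$. Move $p_i$ to such a point, place the edges below it in any allowed way, and keep all the weights. The new endomorphism $K_i'$ equals, up to $O(1)$, the same scalar as $K_i$. Take $s_i'=-k(K_i')^{-1}W_i(x)$, with the optimal vectors below it. The value of $\G-\mu$ changes from $0$ to
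\[k^2\langle K_i^{-1}W_i(p_i),W_i(p_i)\rangle-k^2\langle(K_i')^{-1}W_i(x),W_i(x)\rangle .\]
By \eqref{compare},
\begin{equation}\label{move}
|W_i(x)|^2\le|W_i(p_i)|^2+C(\mu-\mu_0)+C/k\qquad\text{for admissible }x.
\end{equation}

\textbf{Step 4: subharmonicity.} Let $\nu_j$ be the uniform probability measure on the circle of radius $\delta^3$ about $p_j$. Define $\widetilde W_i$ by $\mathcal J\widetilde W_i=\frac1k\sum_{j\ne i}s_j\nu_j$. Then $|\widetilde W_i|\le CL$ everywhere, and $\widetilde W_i=W_i+O(\delta)$ at admissible points. For $j\neq i$, equation \eqref{eig} gives $\widetilde W_i=-\Lambda s_j+O(k^{-3/4})$ on the closed disc of radius $\delta^3$ about $p_j$. On that disc we therefore have $-2\langle s_j,\widetilde W_i\rangle\ge\Lambda|s_j|^2-Ck^{-3/2}$. Hence, as distributions,
\[\Delta|\widetilde W_i|^2\ge-CL^2+\frac1k\sum_{j\ne i}\big(\Lambda|s_j|^2-Ck^{-3/2}\big)\nu_j .\]

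Take a conformal coordinate $\zeta$ centered at a point $x_0$ and isometric there. The mean of a function $f$ over $\{|\zeta|<1/k\}$ is $f(x_0)+\int\Phi\,\Delta f$. The kernel $\Phi\geq0$ is supported in this disc, and there it equals $\frac1{2\pi}\log\frac1{k|\zeta|}+O(1)$. The inadmissible points have area at most $Ck\delta^2$. Therefore
\begin{equation}\label{mean}
\sup_{x\text{ admissible}}|W_i(x)|^2\ge|\widetilde W_i(x_0)|^2+\frac\Lambda k\sum_{j\ne i}|s_j|^2\int\Phi\,d\nu_j-Ck^{-5/4}.
\end{equation}

First take $x_0=p_{j_0}$, where $|s_{j_0}|=1$. Then \eqref{eig}, \eqref{move} and \eqref{mean} give $|s_i|\ge1-Ck^{-3/4}$ for every spoke. Next take $x_0=p_i$. We obtain
\begin{equation}\label{sep}
\frac ck\log\frac1{k\,d(p_i,p_j)}\le C(\mu-\mu_0)+\frac Ck\qquad(j\ne i).
\end{equation}
If $d(p_i,p_j)=\delta$, the left side is at least $ck^{-3/4}$, which is much larger than $\eta$. So (b) is strict for the spokes.

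\textbf{Step 5: the weights and the remaining edges.} Suppose that $\theta_e=\delta$. Transfer weight $\delta^{1/2}$ to $e$ from an edge of weight at least $1/m$. The form evaluated at $s$ decreases by at least $cL|s_e|^2-Ck\delta^{1/2}$. For the star this is at least $cL$, which is much larger than $k\eta$. For the other trees, \eqref{decay} and Step 4 give $|s_e|\ge\exp(-C\log^2k)$, and the decrease is again much larger than $k\eta=k\delta$. Both cases contradict \eqref{compare}. So (a) is strict.

Now let $e$ have children, so that $\eta=\delta$. By \eqref{compare}, no allowed change of the positions below $e$ can increase $g_e$ by more than $Ck\delta/|s_e|^2\le\delta^{1/2}$. With the second term absent if there is only one child, we have
\[g_e=\sum_f\frac{b_f^2}{K_f}-\frac{2b_fb_{f'}G(p_f,p_{f'})}{(k\Lambda)^2}+O(k^{-2}).\]
A change of positions alters each $K_f$ by $O(1)$. Let $b_*=\min_xG(x,p_e)\le-2c_1$. Placing the children within $1/k$ of a minimum point, and $1/k$ apart, achieves
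\[g_e\ge\sum_fb_*^2/K_f-Ck^{-2}\log k.\]
If some $b_f=-c_1$, the actual $g_e$ falls short of this by at least $c/k$. If $d(p_f,p_{f'})=\delta$, it falls short by at least $cL/k^2$, because $b_fb_{f'}\ge c_1^2$. Both are impossible. Finally, (c) keeps $p_f$ at distance at least $c$ from $p_e$. This proves (2).

\textbf{Step 6: clusters.} Let $T$ be the star and take $(p,\theta)$ with $\mu=\mu_0$. By \eqref{sep} the points are at least $c/k$ apart. Minimality in $\theta$ gives $\theta_i=|s_i|^2/|s|^2$, which is comparable to $1/k$. So the error in \eqref{eig} improves to $O(\log k/k)$. Applying \eqref{move} at a point at distance $k^{-4}$ from $p_{j_0}$ then gives $|s_i|=1-O(\log k/k)$ for all $i$.

Replace $p_1,\dots,p_\kappa$ by any $\kappa$ points in the disc of radius $k^{-4}$ about $p_1$, at mutual distances at least $k^{-5}$. Give each of them the vector $s_1$ and the average of the weights $\theta_1,\dots,\theta_\kappa$. The field $W=\frac1k\sum_{j>\kappa}G(\cdot,p_j)s_j$ satisfies $W(p_i)=-\Lambda s_i+O(\kappa\log k/k)$ for $i\le\kappa$, and it varies by $O(k^{-3})$ on the small disc. Both before and after the replacement, the terms of $\G-\mu_0$ involving these $\kappa$ spokes therefore add up to
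\[\sum_{i\le\kappa}\big(k\Lambda|s_i|^2+2k\langle s_i,W(p_i)\rangle\big)+O(\kappa^2\log k)=-\kappa k\Lambda+O(\kappa^2\log k).\]
The new vector has squared norm at least $k/2$. After normalizing it,
\[H\le\mu_0+Ck^{-4/5}\log k\le\mu_0+\eta/2.\]
The construction is symmetric in the $\kappa$ points, and $c\kappa^{-3}\ge1/k$. So it maps every cycle of Theorem \ref{braid} into $\{H\le\mu_0+\eta/2\}/S_k$, with the same monodromy. This proves (3).
\end{proof}

\section{Gluing Theorem}

Keep the tree $T$ of Section 3 and put
\[\varepsilon=e^{\pi\mu_0}\in[e^{-Ck},e^{-ck}],\qquad\rho=\varepsilon^{2/3}.\]
We write $a\lesssim b$, or $a=O_*(b)$, for $|a|\le\delta^{-C}b$. Any fixed positive power of $\varepsilon$ absorbs such a factor when $k$ is large.

\subsection{The approximate sphere}
For $p\in S^2$ let $z_p$ be a stereographic coordinate centered at $p$, scaled so that $v^*g=|dz_p|^2$ at $p$. It is defined up to a rotation. For $q$ near $p$ we fix the rotation of $z_q$ by transporting that of $z_p$ along the round geodesic.

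Give each edge $e$ points $p_e,q_e\in S^2$, a number $t_e\in\mathbb C^*$, and a vector $\tau_e\in T_{v(p_e)}M$. Let $y_e$ be the orthogonal projection of $v(q_e)-v(p_e)$ to $dv(T_{p_e}S^2)$. We use it as a coordinate for $q_e$ near $p_e$. Write $\xi=(p,q,t)$. Let $\mathcal P$ be the set of $(\xi,\tau)$ for which positions of edges sharing a vertex are more than $\delta/2$ apart, and
\[|y_e|<\varepsilon/\delta,\qquad|\tau_e|<\varepsilon/\delta,\qquad\delta^2<|t_e|/\varepsilon^2<1/\delta .\]
Derivatives on $\mathcal P$ are taken in the variables $p$, $y/\varepsilon$, $\tau/\varepsilon$ and $\log t$. The estimates below hold equally when $\delta$ is replaced by $\delta/2$ in this definition.

Take one copy of $S^2$ for each vertex. For each edge, remove the disc $|z_p|<|t|^{1/2}$ from the parent and the disc $|z_q|<|t|^{1/2}$ from the child, and glue by
\[zw=t,\qquad z=z_p,\quad w=\overline{z_q}.\]
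Since $T$ is a tree, the result $S_\xi$ is conformally a sphere. The inclusion of the part coming from a vertex $a$ extends to a conformal diffeomorphism $m_a:S^2\to S_\xi$, which we call a \emph{chart}. Adjacent charts have opposite orientations.

The \emph{tube} of an edge is $\{|z|,|w|\le2\rho\}$. Its \emph{neck} is $\{|z|,|w|\le\rho\}$, a cylinder of length $\ell=\log(\rho^2/|t|)\le Ck$. We give $S_\xi$ a conformal metric which equals $|dz/z|^2$ on $\{|z|,|w|\le\delta^2\}$ and equals $v^*g$ where the local coordinates exceed $2\delta^2$. Its area, diameter, inverse injectivity radius and curvature derivatives are $O_*(1)$. So are the constants in the Sobolev and elliptic estimates.

Let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On a tube let $\alpha=v-v(p)$, computed on the parent as a function of $z$, and let $\beta=v-v(q)$, computed on the child as a function of $w$. Let $\omega$ be $0$ for $|z|\ge\rho$, $1$ for $|w|\ge\rho$, and affine in $\log|z|$ on the neck. With $Y=v(q)-v(p)$, put
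\[U'=v(p)+\chi(|w|/\rho)\alpha+\chi(|z|/\rho)\beta+\omega Y .\]
Define the Lipschitz map $U:S_\xi\to M$ to be $\Pi(U')$ on the tubes and $v$ elsewhere.

Let $P_e$ be the orthogonal projection onto $T_{v(p_e)}M$. The \emph{jump} of $u$ across the neck $e$ is
\[[u]_e=P_e\big(\text{mean of }u\text{ on }\{|z|=\rho\}-\text{mean of }u\text{ on }\{|w|=\rho\}\big).\]
We work with
\begin{equation}\label{hat}
\widehat E(u)=E(u)-\sum_e\frac\pi{\ell_e}\Big|[u]_e-\frac{\ell_e}{2\pi}\tau_e\Big|^2 .
\end{equation}
The subtracted term decouples the spheres in the second variation. It vanishes, together with its first derivatives, once $\widehat E$ is critical in $\tau$.

On the sphere of a vertex $a$, let $\psi_a$ be a cutoff which vanishes where the coordinate of one of its necks is at most $2\delta^2$, and equals $1$ where all of them are at least $3\delta^2$. Let $\mathcal X$ be the space of $X\in W^{1,4}(S_\xi;U^*TM)$ such that
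\begin{equation}\label{orth}
\int\psi_a\langle X\circ m_a,dv(Z)\rangle=0\quad\text{for all vertices $a$ and all conformal fields }Z .
\end{equation}

We identify the surfaces $S_\xi$ for nearby $\xi$ as follows. Near each neck we keep the coordinate $z$ on $\{\rho/2\le|z|\le4\delta^2\}$, and likewise $w$. We interpolate with the identity at scale $\delta$, and we stretch and twist the middle of the neck. The spaces $\mathcal X$ are identified by projection. Then $\widehat E(\Pi(U+X))$ is a smooth function of $(\xi,\tau,X)$ for small $X$, and its derivatives of each fixed order are $O_*(1)$.

\subsection{Statement and proof of the gluing theorem}

\begin{theorem}[Gluing Theorem]\label{glue}
For large $k$ there is a smooth $\Aut(T)$-invariant function $F$ on $\mathcal P$ with the following properties.
\begin{enumerate}
\item $\|F-(m+1)A-F_0\|_{C^2}\le\varepsilon^{9/4}$, where
\[F_0=-\frac12\widetilde\G\tau\cdot\tau-\sum_e\langle\tau_e,y_e\rangle-4\pi\sum_e\Re t_e .\]
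Here $\widetilde\G$ is a symmetric form on $\bigoplus T_{v(p_e)}M$ of norm at most $k^C$. It is the sum of a form depending only on $p$ and of $\bigoplus\frac1{2\pi}\log\frac1{|t_e|}$. Its restriction to $\bigoplus\mathcal N_{p_e}$ is the form $\G(p,|t|)$ given by \eqref{GG}.
\item Every critical point of $F$ gives an immersed minimal sphere $u$ with $E(u)=F$ and
\[\Ind(u)=(m+1)\iota+\Ind(F)-mn .\]
The sphere is nondegenerate exactly when the critical point is.
\end{enumerate}
\end{theorem}

\begin{proof}
We will use the relations $|t|\lesssim\varepsilon^2$, $\rho^2=\varepsilon^{4/3}$, $|t|/\rho\lesssim\varepsilon^{4/3}$ and $e^{-\ell}\lesssim\varepsilon^{2/3}$. Put $f(X)=\sum_e\langle\tau_e,[X]_e\rangle$.

\begin{claim}\label{c1}
We have $d\widehat E(U)=f+O_*(\varepsilon^{4/3})$ in $W^{-1,4}$, and
\[\widehat E(U)=(m+1)A-\sum_e\Big(4\pi\Re t_e+\langle\tau_e,y_e\rangle+\frac{\ell_e}{4\pi}|\tau_e|^2\Big)+O_*(\varepsilon^{7/3}).\]
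\end{claim}

\begin{proof}[Proof of the claim]
On a tube, $U'$ is within $O_*(\rho^2)$ in $C^{0,1}$ of a map into the affine tangent space of $M$ at $v(p)$. That map is at distance $O_*(\rho)$ from $v(p)$ in $C^{0,1}$. Hence $U-U'=O_*(\rho^2)$ in $C^{0,1}$, and $U-U'$ vanishes on the boundary of the tube. Also
\[\Delta U'=Y\Delta\omega+O_*(\varepsilon^{4/3}),\qquad[U]=-y+O_*(\varepsilon^{4/3}).\]
The term $\omega Y$ contributes $-\frac{2\pi}\ell\langle y,[X]\rangle+O_*(\varepsilon^{4/3})$ to $dE(U)X$. This cancels the derivative of $-\frac\pi\ell|[u]|^2$. Outside the tubes $U$ is harmonic. The first assertion follows.

Integration by parts shows that the energies of $U$ and $U'$ differ by $O_*(\varepsilon\rho^2)$. We expand the energy of $U'$. The terms with $\alpha$ alone and with $\beta$ alone restore the energy of $v$ on the two discs of radius $2\rho$, up to $O_*(|t|^2/\rho^2)$. The term with $\omega Y$ alone gives $\pi|Y|^2/\ell$. Its cross terms with $\alpha$ and $\beta$ involve only their circle means, and are $O_*(\varepsilon\rho^2)$.

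In the cross term between $\alpha$ and $\beta$ we may replace them by their linear parts $\alpha_1,\beta_1$, at a cost of $O_*(|t|\rho)$. These are harmonic. Integrating by parts on each side of the circle $|z|=|t|^{1/2}$, we find that the cross term is
\[-2\int_0^{2\pi}\langle\alpha_1,\beta_1\rangle\,d\vartheta=-2\int_0^{2\pi}\Re(z_p\overline{z_q})\,d\vartheta+O_*(\varepsilon^3)=-4\pi\Re t+O_*(\varepsilon^3).\]
Substituting in \eqref{hat} gives the second assertion.
\end{proof}

Let $\mathcal H$ be the Hessian at $X=0$ of $X\mapsto\widehat E(\Pi(U+X))$, restricted to $\mathcal X$.

\begin{claim}\label{c2}
$\mathcal H:\mathcal X\to W^{-1,4}$ is invertible modulo the constraints \eqref{orth}, with $\|\mathcal H^{-1}\|\lesssim1$. Its index is $(m+1)\iota$. There is a form $\widetilde\G$ as in the theorem such that
\[f(\mathcal H^{-1}f)+\sum_e\frac{\ell_e}{2\pi}|\tau_e|^2=\widetilde\G\tau\cdot\tau+O_*(\varepsilon^{7/3}).\]
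\end{claim}

\begin{proof}[Proof of the claim]
Trivialize $U^*TM$ on each tube by $P_e$, and likewise $v^*TM$ on the corresponding discs of radius $2\rho$. Given $X\in H^1$, let $X_a$ be the section of $v^*TM$ on the sphere $a$ which agrees with $X$ outside the discs of radius $\rho$ and is harmonic inside them. Let $X_e^\circ\in H^1_0(\text{neck }e)$ be the difference between $X$ and the harmonic function on the neck with the same boundary values. The map $X\mapsto(X_a,X_e^\circ)$ and its inverse have norm $O_*(1)$.

On a tube $|\nabla U|\lesssim\rho$. So the contribution of the tube to $\delta^2E$ is the Dirichlet integral of $P_eX$, up to $O_*(\rho)\|X\|_{H^1}^2$. By the $L^4$ Sobolev inequality, the same holds for the contribution of the discs to $Q$, with $\rho^{1/2}$ in place of $\rho$. Now expand in Fourier series. The Dirichlet integral of a harmonic function on the neck is $\frac{2\pi}\ell|[X]|^2$, plus $1+O(e^{-\ell})$ times the Dirichlet integrals of the harmonic extensions of its boundary values to the two discs. The first term is cancelled by \eqref{hat}. Hence
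\[\mathcal H(X,X)=\sum_aQ(X_a,X_a)+\sum_e\int|\nabla X_e^\circ|^2+O_*(\varepsilon^{1/3})\|X\|_{H^1}^2 .\]

On each sphere, $H^1$ is the direct sum of the sections harmonic in the discs and of $H_0^1(\text{discs})$. Up to $O_*(\varepsilon^{1/3})$, these summands are $Q$-orthogonal, and $Q$ is the Dirichlet form on the second. Both $f$ and the constraints \eqref{orth} vanish on $H^1_0(\text{discs})$ and on $H_0^1(\text{necks})$. So, after adding positive definite summands on which $f$ vanishes, $\mathcal H$ is an $O_*(\varepsilon^{1/3})$ perturbation of $m+1$ copies of $Q$, each restricted by \eqref{orth}.

Since $v$ is nondegenerate, each copy has index $\iota$ and an inverse of norm at most $C$. This gives the index and the $H^1$ bound for $\mathcal H^{-1}$. The $W^{1,4}$ bound follows from the elliptic estimate, because $\mathcal H$ is $-\Delta$ plus lower order and finite rank terms of size $O_*(1)$. It also gives
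\[f(\mathcal H^{-1}f)=\sum_af_a(Q^{-1}f_a)+O_*(\varepsilon^{7/3}).\]
Here $f_a$ pairs $\tau_e$ with the mean over the circle of radius $\rho$ at each child edge $e$ of $a$, and pairs $-\tau_e$ with that mean at the parent edge. Its norm on $H^1$ is at most $k^C|\tau|$. Setting $q_e=p_e$ changes the sum by $O_*(\varepsilon^3)$.

If every $\tau_e$ is normal, then up to $O_*(\varepsilon\rho)$ the functional $f_a$ depends only on $X^\perp$. By \eqref{schur}, the sum is then computed by double circle means of $G$. Two different circles give $\pm G(p_e,p_f)+O_*(\rho)$. A circle paired with itself gives $\frac1{2\pi}\log\frac1\rho+R(p_e)+O_*(\rho)$, and each edge has two circles. Since $\ell+2\log(1/\rho)=\log(1/|t|)$, we obtain $\G(p,|t|)$ up to $O_*(\rho)$. We define $\widetilde\G$ from $\sum_af_a(Q^{-1}f_a)+\sum_e\frac{\ell_e}{2\pi}|\tau_e|^2$, at $q=p$, by replacing its normal block with $\G(p,|t|)$.
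\end{proof}

By the two claims and the contraction principle, $\widehat E(\Pi(U+X))$ has a unique critical point $X\in\mathcal X$ with $\|X\|_{W^{1,4}}\le\varepsilon^{1/2}$. It satisfies
\[X=-\mathcal H^{-1}f+O_*(\varepsilon^{4/3})=O_*(\varepsilon),\]
and the Hessian there has index $(m+1)\iota$. Put $u=\Pi(U+X)$ and $F=\widehat E(u)$. Then
\[F=\widehat E(U)-\tfrac12f(\mathcal H^{-1}f)+O_*(\varepsilon^{7/3})=(m+1)A+F_0+O_*(\varepsilon^{7/3}).\]
The derivatives of $F$ and $F_0$ up to order $100$ are $O_*(1)$, by the implicit function theorem and the identifications above. Interpolation along lines bounds the $C^2$ norm of the error by $O_*(\varepsilon^{\frac73\cdot\frac{98}{100}})$, which is less than $\varepsilon^{9/4}$. This proves (1).

Now let $(\xi,\tau)$ be a critical point of $F$. Criticality in $\tau$ gives
\begin{equation}\label{flux}
[u]_e=\ell_e\tau_e/2\pi .
\end{equation}
So $E(u)=F$, and $(\xi,X)$ is a critical point of the function $\mathcal E(\xi,X)=E(\Pi(U_\xi+X))$. The tension field of $u$ comes only from the multipliers of \eqref{orth}, so $u$ is smooth.

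We count the index of $\widehat E$ in the variables $(\xi,\tau,X)$ in two ways. Eliminating $X$ gives $(m+1)\iota+\Ind(F)$. Eliminating $\tau$, in which $\widehat E$ is negative definite, gives $mn+\Ind(\mathcal E)$. In the same way, $F$ and $\mathcal E$ have the same nullity.

\begin{claim}\label{c3}
The map $u$ is harmonic, $\Ind(u)=\Ind(\mathcal E)$, and the kernel of $\delta^2E(u)$ has dimension six more than the nullity of $\mathcal E$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\tilde u:S_\xi\to M$ be smooth and near $u$, and let $\tilde m_a$ be charts near $m_a$. Along each edge, the transition map is an orientation reversing M\"obius map with a large dilation. By the singular value decomposition it has the form $z_p\overline{z_q}=t$ for unique nearby $(p,q,t)$. These depend smoothly on the charts, and $p,q$ do so with bounded derivatives. Thus the charts determine parameters $\tilde\xi$ and a conformal identification of $S_\xi$ with $S_{\tilde\xi}$. Under it, $\tilde u=\Pi(U_{\tilde\xi}+\tilde X)$.

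The conditions \eqref{orth} for $\tilde X$ are $6(m+1)$ equations for the $6(m+1)$ parameters of the charts. On the support of $\psi_a$ we have $U=v$ and $X=O_*(\varepsilon)$. So at $u$ the derivative of these equations is, up to $O_*(\varepsilon)$, block diagonal with the invertible blocks $\int\psi_a\langle dv(Z),dv(Z')\rangle$. By the implicit function theorem they have a unique solution near $(m_a)$, which depends smoothly on $\tilde u$.

Every smooth variation of $u$ is therefore, up to M\"obius reparametrization, a variation of $(\xi,X)$ with $X\in\mathcal X$. Hence $u$ is harmonic. The linear map taking a variation field of $u$ to $(\dot\xi,\dot X)$ extends continuously to $W^{1,4}$, and it pulls the Hessian of $\mathcal E$ back to $\delta^2E(u)$. It is onto: fix the chart of the root, and then $\dot\xi$ determines the other charts and $\dot X$ determines the field. Its kernel is the six dimensional space of M\"obius fields, which corresponds to moving the chart of the root.
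\end{proof}

It remains to show that $u$ is an immersion. Being a harmonic sphere, $u$ is weakly conformal, so it is enough to check that $du\ne0$. Write $\tau_e=\tau_e^\top+\tau_e^\perp$, tangential and normal to $v$. By (1), criticality in $y_e$, $\arg t_e$ and $\log|t_e|$ gives
\[\tau_e^\top=O_*(\varepsilon^{5/4}),\qquad\operatorname{Im}t_e=O_*(\varepsilon^{9/4}),\qquad|\tau_e|^2=16\pi^2\Re t_e+O_*(\varepsilon^{9/4}).\]
Thus $\varepsilon\lesssim|\tau_e^\perp|$.

Consider first the part of a sphere on which all of its neck coordinates are at least $\varepsilon^{5/6}$. On a neighborhood of this part, $u$ and $v$ are harmonic maps that differ by $O_*(\varepsilon)$. By elliptic estimates they also differ by $O_*(\varepsilon)$ in $C^1$. Since $\varepsilon^{5/6}\lesssim|dv|$ there, we get $du\ne0$.

On a neck we have $|\nabla u|\lesssim\rho$. So the function $h=\langle u,\tau^\perp\rangle/|\tau^\perp|$ satisfies $\Delta h=O_*(\rho^2)$, and it oscillates by $O_*(\varepsilon)$ on each boundary circle. Its nonconstant Fourier modes are therefore $O_*(\varepsilon(|z|+|w|)/\rho+\rho^2)$ in $C^1$ in the interior. By \eqref{flux}, on $\{|z|,|w|\le\varepsilon^{5/6}\}$ we obtain
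\[\frac{\partial h}{\partial\log|z|}=\frac{|\tau^\perp|}{2\pi}+O_*(\varepsilon^{7/6})\ne0 .\]
This completes the proof of Theorem \ref{glue}.
\end{proof}

\subsection{Reduction to the function $H$}
Let $\mathcal O$ be the set of $(\sigma,p,\theta)$ with $(p,\theta)\in\mathcal D$, $|\sigma|=1$ and $H<\mu_0+\eta$. By Lemma \ref{repulsion}(2) it is a manifold without boundary, of dimension $m(n+1)-2$. The sets $\{H\le\mu_0+\eta'\}$ with $\eta'<\eta$ are compact subsets of $\mathcal O$.

\begin{proposition}\label{reduce}
There is a smooth $\Aut(T)$-invariant function $\widetilde H$ on $\mathcal O$ with $|\widetilde H-H|\le\varepsilon^{1/5}$ and the following property. A critical point of $\widetilde H$ of index $j$ gives a critical point of $F$, and hence an immersed minimal sphere $u$, with
\[E(u)=(m+1)A-4\pi e^{2\pi\widetilde H},\qquad\Ind(u)=(m+1)\iota+3m-1-j .\]
The sphere is nondegenerate exactly when the critical point is. Distinct critical points of $\widetilde H$ give distinct critical points of $F$.
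\end{proposition}

\begin{proof}
Write $\tau^\perp=r\sigma$ and $|t_e|=\Theta\theta_e$, with $r,\Theta>0$. Fix $(\sigma,p,\theta)\in\mathcal O$ and regard $F_0$ as a function of $(y,\tau^\top,\arg t,r,\log\Theta)$.

The variables $y$ and $\tau^\top$ are paired by $-\sum\langle\tau_e^\top,y_e\rangle$, and $y$ occurs nowhere else. So they form a nondegenerate block of index $2m$, which is critical at $\tau^\top=0$ and a value $|y|\le k^C\varepsilon$. Each $\arg t_e$ has a nondegenerate minimum at $0$. What remains is
\[-\frac{r^2}2\Big(H-\frac{\log\Theta}{2\pi}\Big)-4\pi\Theta .\]
This has a nondegenerate critical point of index one at $\Theta=e^{2\pi H}$, $r=4\pi\Theta^{1/2}$, with value $-4\pi e^{2\pi H}$. Since $\varepsilon^2\le\Theta\le2\varepsilon^2$, the point lies well inside $\mathcal P$. In the scaled variables, the Hessian there is $\varepsilon^2$ times a matrix whose inverse is $O_*(1)$.

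By Theorem \ref{glue}(1) and the implicit function theorem, $F$ has a unique nearby critical point in these variables. It is nondegenerate, has index $2m+1$, and depends smoothly on $(\sigma,p,\theta)$. Write its value as $(m+1)A-4\pi e^{2\pi\widetilde H}$. Then $\widetilde H-H=O_*(\varepsilon^{1/4})$.

Critical points of $\widetilde H$ give critical points of $F$ with the same nullity. Because of the minus sign,
\[\Ind(F)=(2m+1)+\big(m(n+1)-2-j\big).\]
Now apply Theorem \ref{glue}(2).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Since $g$ is bumpy, the given sphere $v$ is nondegenerate. Let $T$ be the star, so that $m=k$ and $\Aut(T)=S_k$ acts freely on $\mathcal O$. The spheres of Proposition \ref{reduce} are immersed, so they are nondegenerate as well. Hence $\widetilde H$ is a Morse function on $\mathcal O/S_k$.

Choose a regular value $h_0$ between $\mu_0+2\eta/3$ and $\mu_0+3\eta/4$. The set $\{\widetilde H\le h_0\}/S_k$ is compact and contains $\{H\le\mu_0+\eta/2\}/S_k$. The monodromy map is defined on all of $\mathcal O/S_k$. So by Lemma \ref{repulsion}(3), the $j$th Betti number of $\{\widetilde H\le h_0\}/S_k$ is at least $b(j)$ for $j\le\kappa/2$. By the Morse inequalities, $\widetilde H$ has at least $b(j)$ critical points of index $j$ on $\mathcal O/S_k$. By Lemma \ref{distinct} they give at least $b(j)/2$ distinct images.

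Given a large integer $I$, let $k$ be the least integer for which
\[j:=(k+1)\iota+3k-1-I\ge\kappa/4 .\]
When $k$ increases by one, $j$ increases by $\iota+3$. So $j\le\kappa/2$, and $j\ge cI^{1/10}$. The spheres just found have index exactly $I$, and \eqref{bj} gives the required count.\qed

\subsection{Proof of Corollary \ref{cor}}
In case (1) the universal cover is $S^3$, by the Poincar\'e conjecture, and the lifted metric is bumpy. It contains an embedded minimal sphere of index one \cite[Theorem 1.1]{HK}. This projects to an unstable immersed minimal sphere in $M$.

In case (2) there is a minimal sphere by \cite{SU}. It is a branched cover of a prime minimal sphere or projective plane. For a generic metric, prime minimal surfaces, orientable or not, have no branch points \cite{Mo2}. So $M$ contains an immersed minimal sphere. Its index is at least $(n-3)/2>0$ by \cite{MM}. In both cases Theorem \ref{main} applies.\qed

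\subsection{Proof of Theorem \ref{exp}}
Let $n=3$ and let $T$ be any $k$-tree. Since $\varepsilon^{1/5}$ is much smaller than $\eta$, the function $\widetilde H$ attains its minimum on $\mathcal O$. So $T$ gives an immersed minimal sphere of area less than $(2k+1)A$. By Lemma \ref{distinct}, nonisomorphic trees give different images. It remains to count trees.

Put $l=\lceil2\log_2k\rceil$. Take a path with $l+2$ edges, starting at a root. At each of its first $l$ vertices, choose whether to attach one extra leaf. This gives $2^l\ge k^2$ nonisomorphic rooted trees, each with at most $2l+2$ edges. Choose any $N_k=\lfloor k/3l\rfloor$ of them, and hang them on different spokes of the star. The result is a $k$-tree, and different choices give nonisomorphic trees. Their number is at least
\[\binom{k^2}{N_k}\ge k^{N_k}\ge e^{ck}.\]
Taking $k$ maximal with $(2k+1)A\le a$ proves the first assertion. The second follows from \cite[Theorem 1.1]{HK}.\qed

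\appendix
\section{Distinctness of the Images}

\begin{lemma}\label{distinct}
Let $k$ be large. If two spheres given by Theorem \ref{glue} for $k$-trees $T,T'$ have the same image, then $T$ and $T'$ are isomorphic. For a fixed tree, each image comes from at most two $\Aut(T)$-orbits of critical points of $F$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the group of diffeomorphisms $\gamma$ of $S^2$ with $v\circ\gamma=v$. Since $v$ is an immersion, $\Gamma$ acts freely. So it has order at most two, and a nontrivial element reverses orientation.

By unique continuation, two immersed minimal spheres with the same image are universal covers of the same generically injective immersed surface. They therefore differ by a conformal diffeomorphism. So we may regard them as one map $u$ with two systems of charts, $(m_a)$ and $(m'_{a'})$. Let $\bar\varepsilon$ be the larger of the two values of $\varepsilon$.

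Call $\Omega_a=m_a(\{\psi_a=1\})$ the \emph{sheet} of $a$. On $\{\psi_a=1\}$ we have $u\circ m_a=v+O_*(\bar\varepsilon)$ in $C^1$. In the metric $u^*g$, the complement of all the sheets has area at most $Ck\delta^4$. So each sheet $\Omega'_{a'}$ meets some sheet $\Omega_a$ in a set of area at least $c/k$.

The conformal map $\gamma_a=(m'_{a'})^{-1}\circ m_a$ of $S^2$ then has conformal factor $1+o(1)$ on a set of area at least $c/k$. So its dilation is at most $Ck$. Consequently it maps all of $\{\psi_a=1\}$, apart from a set of area at most $k^C\delta^4$, into $\{\psi'_{a'}=1\}$. Off a set of area $o(1)$, we thus have $v\circ\gamma_a=v+O_*(\bar\varepsilon)$ and $|d\gamma_a|=1+o(1)$. By compactness $\gamma_a$ is close to an element of $\Gamma$. Since $v$ is an immersion, linearizing at that element shows that $\gamma_a$ is within $O_*(\bar\varepsilon)$ of it. In particular $a\leftrightarrow a'$ is a bijection between the vertices.

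A vertex $a$ separates two other vertices in $T$ exactly when their sheets, seen in the chart $m_a$, lie in different discs of radius $2\rho$. Such discs are at least $\delta/3$ apart. So this relation is preserved by the bijection, which is therefore an isomorphism of trees. It preserves the root, the only vertex of valence $k$.

Suppose now that $T=T'$, and relabel so that $a'=a$. Orientations alternate in both systems of charts. So all the $\gamma_a$ are within $O_*(\varepsilon)$ of one and the same $\gamma\in\Gamma$. Both systems solve the equations \eqref{orth} for $u$. As in the proof of Claim \ref{c3}, these equations have at most one solution within distance $\varepsilon^{1/2}$ of a given solution. So there is at most one system of charts for each $\gamma\in\Gamma$. The charts determine $\xi$, and \eqref{flux} then determines $\tau$.
\end{proof}

\end{document}
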